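\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{con}[thm]{Construction}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathcal H}
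\newcommand{\sL}{\mathcal L}
\newcommand{\map}{\rightarrow}

\title{The least singular degenerations of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}

This paper determines how mild the singularities of a singular limit of $\bP^n$ can be, and which limits are the mildest. The question comes from moduli theory. Hacking \cite{Ha} compactifies the space of plane curves by letting the plane degenerate together with the curve, and reduces the description of the boundary to the classification of the degenerate planes. DeVleming \cite{DeV} extends the construction to hypersurfaces, where one needs to know the degenerations of $\bP^n$.

We work over $\bC$. A \emph{degeneration} of a smooth projective variety $V$ is a normal variety $X$ which is the fibre over $0$ of a flat projective family $\cX/T$ over a smooth curve, all other fibres being isomorphic to $V$. For the varieties $V$ considered here $K_X$ is automatically $\bQ$-Cartier. We write $\mld(X)$ for the infimum of the log discrepancies of the divisors over $X$ with centre in $\Sing X$. Thus $X$ is terminal iff $\mld(X)>1$, and $\mld(X)=\infty$ if $X$ is smooth.

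The log terminal degenerations of $\bP^2$ are classified in \cite{Ma}, \cite{HP} and the log canonical ones in \cite{Ha}; see \cite{CU} for rational singularities. Every terminal degeneration of $\bP^3$ is smooth \cite{DeV}, and the canonical ones are listed in \cite{ADL}, \cite{HoP}. In arbitrary dimension, H\"oring and Peternell \cite{HoP} show that a log terminal degeneration with semistable tangent sheaf is $\bP^n$. For $n\ge 4$ singular terminal degenerations exist, and DeVleming, Li and Torres \cite{DLT} construct infinitely many log terminal ones. The simplest example goes back to Mori \cite{Mo}. Given a quadratic form $Q(x_0,\dots,x_n)$ of rank at least $3$, write
$$X_Q=(Q(x)=0)\subset \bP(1^{n+1},2),$$
where the last coordinate is $y$. The family $(Q=ty)$ smoothes the cone $X_Q$ to $\bP^n$. We prove that these cones are extremal.

\begin{thm}\label{thm-bound}
Let $X$ be a singular degeneration of $\bP^n$, $n\ge 3$. Then
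$$\mld(X)\le \frac{n-1}{2}.$$
Equality holds for $X_Q$ when $Q$ is nondegenerate.
\end{thm}

\begin{thm}\label{thm-classn}
Let $X$ be a singular degeneration of $\bP^n$, $n\ge 6$. The following are equivalent:
\begin{enumerate}
\item $\mld(X)>\frac{n-2}{2}$.
\item $\mld(X)=\frac{n-1}{2}$.
\item $X\cong X_Q$ for a quadratic form $Q$ of rank greater than $\frac n2+1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-quadric}
Let $X$ be a degeneration of the smooth quadric of dimension $n\ge 6$. If $\mld(X)>\frac{n-2}{2}$ then $X$ is a quadric in $\bP^{n+1}$. The constant $\frac{n-2}{2}$ is optimal.
\end{thm}

The case $n=3$ of Theorem~\ref{thm-bound} is DeVleming's theorem quoted above. We make no assumption on the index of $X$, on the dimension of its singular locus, or on the singularities of the total space. DeVleming and Stapleton \cite{DS} ask which log terminal degenerations of $\bP^n$ with isolated singularities exist besides cones. By Theorem~\ref{thm-classn} there are none with $n\ge 6$ and $\mld(X)>\frac{n-2}{2}$.

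These results fall short of a classification of all log terminal degenerations, and they do not settle Mori's question \cite{Mo} on smooth limits of hypersurfaces of prime degree. We do not know whether Theorem~\ref{thm-classn} holds for $n=4,5$, or whether $\mld(X)>\frac{n-3}{2}$ already forces a singular $X$ to be some $X_Q$ (compare Example~\ref{ex-two}).

The proofs are arranged as follows. Sections~\ref{setup} and \ref{curves} set up the limit $H$ of the hyperplane class and bound the degrees of rational curves through a general point of $X$. In Section~\ref{bound} we specialise the line through two general points. If $X$ is singular this line must break, and Theorem~\ref{thm-bound} follows. The main step is in Section~\ref{direction}. There we consider the tangent direction of the line as a function of the two points, and show that it extends over the special fibre wherever the line is forced to break. Comparing with the Euler sequence, we find that the curves of degree at most $1$ through a general point of $X$ sweep out a divisor. We deduce Theorem~\ref{thm-classn} in Section~\ref{classn} and prove Theorem~\ref{thm-quadric} in Section~\ref{quadric}. Section~\ref{examples} contains the examples.

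The rational map $\phi$ defined by the limit of the linear system of hyperplanes is the main tool of \cite{HoP}, where it is also shown that $X\cong\bP^n$ if $\phi$ is generically finite. Specialising lines is the basic method in the rigidity theorems for smooth limits \cite{Hw}, \cite{HM}. The use of curves through a point to bound multiplicities of divisors, as in Lemma~\ref{lem-jets}, is standard; see \cite[Chapter V]{Ko}.

\section{The limit of the hyperplane class}\label{setup}

\begin{notn}
Let $V$ be $\bP^n$ or the smooth quadric of dimension $n$, where $n\ge3$. Write $-K_V=\cO_V(r)$, so $r=n+1$ or $r=n$. Let $X\subset\cX/T$ be a degeneration of $V$. Let $X^0$ be the smooth locus of $X$ and $\cX^0$ the locus where $\cX/T$ is smooth.

We freely shrink $T$ and make finite base changes; this does not change $X$. So we may assume that $T$ is affine, that a function $t$ generates the ideal of $0$, and that $\cX-X\cong V\times(T-0)$. Let $\sH$ be the closure of a hyperplane section. The variety $\cX$ is normal, and $\Cl(\cX)$ is generated by $\sH$ and fibres because $X$ is irreducible. Hence $\sH$ is $\bQ$-Cartier and relatively ample. Its restriction $H$ is an ample Weil divisor on $X$ with $-K_X\sim rH$. The \emph{degree} of a curve $C\subset X$ is $\deg C=H\cdot C$.

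Write $\cR=\bigoplus_{j\ge0}H^0(\cX,\cO_{\cX}(j\sH))$ and $R=\cR/t\cR$. Then $X=\Proj R$ and
$$\dim R_j=h^0(V,\cO_V(j)).$$
A section which vanishes on $X$ is divisible by $t$. So $R$ is a subring of $\bigoplus H^0(X^0,jH)$, and in particular a domain. We may assume that $\cR_1$ is free, and we fix a basis $x_0,x_1,\dots$. These sections are linearly independent on $X$. They define a rational map $\phi$ on $X$, and we let $Z$ denote the closure of its image. Thus $Z$ lies in no hyperplane.
\end{notn}

\begin{lem}\label{lem-finite}
Suppose $\dim Z=n$. If $V=\bP^n$ then $X\cong\bP^n$. If $V$ is a quadric then $X$ is a quadric.
\end{lem}

\begin{proof}
The homogeneous coordinate ring of $Z$ is a subring of $R$. It is a polynomial ring in the first case, and the ring of a hypersurface of degree at least $2$ in the second. In both cases its Hilbert function is at least that of $R$, so it equals $R$.
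\end{proof}

\begin{lem}\label{lem-prime}
If $\mld(X)>2$ then every member of $|H|$ is a prime divisor.
\end{lem}

\begin{proof}
We first show that $X$ is smooth in codimension $3$. Suppose $\Sing X$ has a component of codimension $c\le3$. Cut $X$ by $n-c$ general very ample divisors, and restrict a log resolution of $X$. We obtain a singular variety of dimension $c$ with $\mld>2$. But over a singular point of a surface there is a divisor of log discrepancy at most $1$, and over a singular terminal point of a $3$-fold there is a divisor of log discrepancy at most $2$ (\cite{Ka} for index greater than $1$, \cite{Mar} for index $1$). This is a contradiction.

Now let $P\subset X$ be a prime divisor. Embed $\cX/T$ by a multiple of $\sH$ and cut by $n-3$ general hyperplanes. After shrinking $T$ we obtain a smooth family of $3$-folds whose special fibre $Y$ lies in $X^0$ and not in $P$. The other fibres are complete intersections in projective space. So $H^2(Y,\bZ)$ is generated by $H|_Y$, by the Lefschetz theorem. Hence $P|_Y\equiv kH|_Y$ for a positive integer $k$, and $P\cdot H^{n-1}=kH^n\ge H^n$. The lemma follows.
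\end{proof}

\begin{con}\label{con-line}
Let $u,u'\in X^0$ be distinct points. Suppose that, after a base change, $\sigma,\sigma'$ are sections of $\cX/T$ through $u,u'$ whose generic points lie on a line of the generic fibre. Let $\sL\subset\cX$ be the closure of this line. We call the cycle $L=\sum m_iC_i$ of the special fibre of $\sL$ a \emph{limit line} through $u$ and $u'$. Its support contains $u$ and $u'$, the curves $C_i$ are rational \cite[II.2.2]{Ko}, and $\sum m_i\deg C_i=1$. If $V=\bP^n$, there is a limit line through any two points of $X^0$.
\end{con}

\begin{lem}\label{lem-bezout}
Let $V=\bP^n$ and $s_1,\dots,s_{n-1}\in R_j$. Let $C_1,\dots,C_k$ be distinct curves on $X$ such that each $C_i\cap X^0$ is an irreducible component of $(s_1=\dots=s_{n-1}=0)\subset X^0$. Then $\sum\deg C_i\le j^{n-1}$. If $j=1$ the curves $C_i$ are rational.
\end{lem}

\begin{proof}
Lift the sections to $\cR_j$. Every component of their zero locus in $\cX^0$ has dimension at least $2$. A component containing $C_i\cap X^0$ therefore does not lie in $X$. It has dimension exactly $2$, since $C_i\cap X^0$ is a component of its intersection with the Cartier divisor $X$. Let $\cS\subset\cX$ be the closure of the union of these components. The generic fibre of $\cS$ is a union of $1$-dimensional components of an intersection of $n-1$ hypersurfaces of degree $j$ in $\bP^n$. So it has degree at most $j^{n-1}$ by the refined B\'ezout theorem \cite[12.3]{Fu}, and it is a line if $j=1$. The special fibre of the flat family $\cS/T$ has the same degree and contains all the $C_i$.
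\end{proof}

\section{Rational curves of degree at most $1$}\label{curves}

\begin{defn}
A \emph{short curve} is an irreducible rational curve $C\subset X$ with $\deg C\le1$ which meets $X^0$. For $u\in X^0$, let $J_u$ be the union of $\{u\}$ and the short curves through $u$.
\end{defn}

Fix a resolution $\pi\colon\tilde X\map X$ which is an isomorphism over $X^0$, such that $\pi^{-1}(\Sing X)$ is a divisor. For a short curve $C$ with strict transform $\tilde C$, put
$$p(C)=-K_{\tilde X}\cdot\tilde C-2 .$$

\begin{lem}\label{lem-U}
There is a dense open set $U\subset X^0$, on which the $x_i$ have no common zero, with the following properties.
\begin{enumerate}
\item Every short curve $C$ meeting $U$ has $p(C)\ge0$.
\item For $u\in U$, there are only finitely many short curves $C$ through $u$ with $p(C)=0$, and they are smooth at $u$.
\item If $\mld(X)\ge1$, then every short curve $C$ meeting $U$ with $\deg C<1$ satisfies
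$$r\deg C\ge p(C)+1+\mld(X).$$
\end{enumerate}
\end{lem}

\begin{proof}
The short curves form a bounded family, hence so do their strict transforms. Thus the normalisation maps $f\colon\bP^1\map\tilde C$ lie in finitely many components of $\Hom(\bP^1,\tilde X)$. By \cite[II.3.10--11]{Ko} there is a dense open set $U\subset X^0$ such that $f^{\star}T_{\tilde X}$ is globally generated whenever $C$ meets $U$. This bundle has degree $p(C)+2$ and contains $T_{\bP^1}$, which gives (1).

Suppose $p(C)=0$ and $f(0)=u\in U$. The space of maps sending $0$ to $u$ is smooth at $f$ of dimension $h^0(f^{\star}T_{\tilde X}(-1))=2$. This is the dimension of the group of reparametrisations, so there are finitely many such curves through $u$. Likewise the short curves meeting $U$ with $p(C)=0$ form finitely many families of dimension $n-1$. Their singular points lie in a proper closed subset, which we remove from $U$. This proves (2). We also remove the common zeros of the $x_i$.

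For (3), write $K_{\tilde X}=\pi^{\star}K_X+\sum(a_i-1)E_i$, where $a_i\ge\mld(X)\ge1$. Since $H$ is Cartier on $X^0$ and $\deg C$ is not an integer, $C$ meets $\Sing X$. So $\tilde C$ meets some $E_i$ and lies in none. Hence
$$p(C)+2=r\deg C-\sum(a_i-1)E_i\cdot\tilde C\le r\deg C-(\mld(X)-1). \qedhere$$
\end{proof}

We fix $U$ from now on.

\begin{lem}\label{lem-jets}
For $u\in U$ let $N_u\subset R_1$ be the space of sections vanishing to order at least $2$ at $u$. Then every $s\in N_u$ vanishes on $J_u\cap X^0$, and
$$\dim Z\ge\dim R_1-1-\dim N_u .$$
\end{lem}

\begin{proof}
If the divisor of $s$ does not contain a curve $C$ through $u$, then $\deg C\ge2$. This gives the first statement. The right hand side of the inequality is the rank of the differential of $\phi$ at $u$.
\end{proof}

\begin{cor}\label{cor-divisor}
Suppose $\mld(X)>2$, and that for some $u\in U$ there is a divisor $D\in|H|$ with $u\in D$ and $D\cap U\subset J_u$. Then $\dim Z\ge\dim R_1-2$.
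\end{cor}

\begin{proof}
A nonzero $s\in N_u$ vanishes on the nonempty set $D\cap U$. By Lemma~\ref{lem-prime} its divisor is equal to $D$. So $\dim N_u\le1$.
\end{proof}

\section{Bounding the minimal log discrepancy}\label{bound}

In Sections~\ref{bound}, \ref{direction} and \ref{classn} we take $V=\bP^n$ and assume that $X$ is singular.

\begin{prop}\label{prop-half}
For $u\in U$ the set $J_u$ is not dense in $X$. Moreover there is a short curve of degree at most $\frac12$ which meets $U$.
\end{prop}

\begin{proof}
We have $\dim Z<n$ by Lemma~\ref{lem-finite}. So $N_u\ne0$ and $J_u$ is not dense, by Lemma~\ref{lem-jets}. Choose $u'\in U-J_u$ and a limit line through $u$ and $u'$. No component contains both points. So there are two distinct components meeting $U$, and the sum of their degrees is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bound}]
Since $n\ge3$ we may assume $\mld(X)\ge1$. Apply Lemma~\ref{lem-U} to the curve of Proposition~\ref{prop-half}. We obtain $\frac{n+1}{2}\ge1+\mld(X)$, as required. For the case of equality see Example~\ref{ex-cone}.
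\end{proof}

\section{The direction of the line through two points}\label{direction}

In this section we assume in addition that $n\ge4$ and $\mld(X)>\frac{n-2}{2}$. Our goal is the following result.

\begin{thm}\label{thm-sweep}
For general $u\in U$ there is a divisor $D\in|H|$ such that $u\in D$ and $D\cap U\subset J_u$.
\end{thm}

The proof comes after two preliminary results. Let $\cW$ be the complement of the diagonal in $\cX^0\times_T\cX^0$. It is smooth over $T$. Let $q,q'\colon\cW\map\cX^0$ be the projections. For $(v,v')\in\cW$ with $t\neq0$, let
$$\tau(v,v')\subset T_{\cX/T,v}$$
be the tangent line at $v$ to the line in $\bP^n$ through $v$ and $v'$. This defines a rational section $\tau$ of the bundle over $\cW$ which parametrises lines in $q^{\star}T_{\cX/T}$.

For $u\in U$, let $\Sigma_u$ be the set of tangent lines at $u$ of the short curves $C$ through $u$ with $p(C)=0$. It is finite by Lemma~\ref{lem-U}(2).

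\begin{prop}\label{prop-regular}
Let $u\in U$ and $u'\in U-J_u$. Then $\tau$ is regular at $(u,u')$, and $\tau(u,u')\in\Sigma_u$.
\end{prop}

\begin{proof}
Let $L=\sum m_iC_i$ be any limit line through $u$ and $u'$, with $\sigma,\sigma'$ and $\sL$ as in Construction~\ref{con-line}. No component contains both points, so at least two components meet $U$ and every component has degree less than $1$. Lemma~\ref{lem-U}(3) gives
$$n+1>\sum_{C_i\cap U\neq\emptyset}m_i\Bigl(p(C_i)+\frac n2\Bigr).$$
Hence exactly two components meet $U$, each with $m_i=1$ and $p(C_i)=0$. In particular a unique component $C$ passes through $u$. It has multiplicity $1$ and is smooth at $u$.

Thus near $u$ the special fibre of the integral surface $\sL$ is generically reduced with smooth support. By Hironaka's lemma \cite[III.9.12]{Har} it is reduced at $u$. So $\sL$ is smooth over the base at $u$. The relative tangent line of $\sL$ along $\sigma$, which is $\tau(\sigma,\sigma')$ for $t\ne0$, therefore specialises to $T_{C,u}\in\Sigma_u$.

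Now let $\Gamma$ be the closure of the graph of $\tau$, and $\gamma\in\Gamma$ a point over $(u,u')$. Choose an irreducible curve in $\Gamma$ through $\gamma$ on which $t$ is not identically zero. Its normalisation defines a base change and a pair of sections $\sigma,\sigma'$ such that $\gamma$ is the limit of $\tau(\sigma,\sigma')$. So $\gamma\in\Sigma_u$. The morphism $\Gamma\map\cW$ is proper and birational, $\cW$ is smooth, and the fibre over $(u,u')$ is finite. By Zariski's main theorem it is an isomorphism over a neighbourhood of $(u,u')$.
\end{proof}

We compare this with an explicit formula for $\tau$. Over $T-0$ the $x_i$ are homogeneous coordinates on $\bP^n$. The Euler sequence provides sections $\partial_i=\partial/\partial x_i$ of $T_{\bP^n}(-1)$ with $\sum x_i\partial_i=0$. For $\lambda\ne0$ the section $\sum\lambda_i\partial_i$ vanishes only at the point $[\lambda]$, and elsewhere it is tangent to the lines through $[\lambda]$.

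Regard the $\partial_i$ as rational sections of $T_{\cX/T}(-\sH)$ on $\cX^0$. Choose $c\in\bZ$ so that the sections $\theta_i=t^c\partial_i$ are all regular, and do not all vanish on $X^0$. Define
$$\xi(v,v')=\sum_{i=0}^n x_i(v')\,\theta_i(v),$$
a section of $q^{\star}(T_{\cX/T}(-\sH))\otimes q'^{\star}\cO(\sH)$ on $\cW$. Where $t\ne0$ it is nowhere zero and spans $\tau$.

\begin{lem}\label{lem-nonzero}
Let $u\in U$ and $u'\in U-J_u$. Then $\xi(u,u')$ is nonzero and spans a line of $\Sigma_u$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop-regular}, near $(u,u')$ the section $\xi$ takes values in a line subbundle. So its zero locus is a divisor, possibly empty. This divisor is contained in the smooth irreducible fibre $(t=0)$. But $\xi$ does not vanish identically on that fibre, since the $x_i$ are linearly independent on $X$ and some $\theta_i$ is nonzero on $X^0$. So $\xi$ has no zeros near $(u,u')$, and $\xi(u,u')$ spans $\tau(u,u')$.
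\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sweep}]
Choose $u\in U$ at which some $\theta_i$ is nonzero, and trivialise $\cO(H)$ at $u$. Consider the nonzero linear map
$$\Theta\colon\bC^{n+1}\map T_{X,u},\qquad\lambda\mapsto\sum\lambda_i\theta_i(u).$$
Then $\xi(u,u')=\Theta(x(u'))$. By Proposition~\ref{prop-half}, a general point $u'$ is not in $J_u$. So, by Lemma~\ref{lem-nonzero}, $\Theta$ maps the affine cone over $Z$ into a finite union of lines. This cone is irreducible and spans $\bC^{n+1}$. Hence $\Theta$ has rank $1$.

Let $l$ be a linear form defining $\ker\Theta$, and let $D\in|H|$ be the divisor of $l(x)$. The relation $\sum x_i\theta_i=0$ shows that $u\in D$. If $u'\in D\cap U$ and $u'\ne u$ then $\xi(u,u')=0$, so $u'\in J_u$ by Lemma~\ref{lem-nonzero}.
\end{proof}

\section{Classification of the least singular degenerations}\label{classn}

\begin{proof}[Proof of Theorem~\ref{thm-classn}]
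Example~\ref{ex-cone} shows that (3) implies (2), and (2) clearly implies (1). Assume (1). Since $n\ge6$ we have $\mld(X)>2$. By Theorem~\ref{thm-sweep}, Corollary~\ref{cor-divisor} and Lemma~\ref{lem-finite}, $Z$ is a hypersurface in $\bP^n$. Let $e\ge2$ be its degree.

We first show that $e=2$. Choose $n-1$ general linear forms. They define a line which meets $Z$ in $e$ general points. Their zero locus in $U$ is the union of the fibres of $\phi|_U$ over these points, and each of these fibres is nonempty of pure dimension $1$. By Lemma~\ref{lem-bezout}, the closures $C_i$ of their components are rational and $\sum\deg C_i\le1$. There are at least $e\geq 2$ of them, so each has degree less than $1$. Lemma~\ref{lem-U} now gives
$$\deg C_i>\frac{n}{2(n+1)}>\frac13 .$$
Hence $e=2$. We have also proved:
\begin{equation}\tag{$*$}
\begin{gathered}
\text{the closure of each component of a general fibre of $\phi|_U$}\\
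\text{has degree greater than $\tfrac13$.}
\end{gathered}
\end{equation}

Write $Z=(Q=0)$. We claim that $\rank Q\ge5$. Otherwise, in suitable coordinates, $Q$ is $x_0x_1-x_2^2$ or $x_0x_1-x_2x_3$. Then the divisor of $x_0$ on $X$ is contained in the union of the divisors of $x_2$ and $x_3$. This is impossible, because by Lemma~\ref{lem-prime} these are three distinct prime divisors. It follows that
$$A=\bC[x_0,\dots,x_n,y]/(Q),\qquad\deg y=2,$$
is a unique factorisation domain \cite[Exercise II.6.5]{Har}. Its Hilbert series is $(1-z)^{-(n+1)}$, the same as that of $R$. The quadratic forms in the $x_i$ span a subspace of codimension $1$ in $R_2$. Sending $y$ to an element outside this subspace, we obtain a homomorphism $\alpha\colon A\map R$ which is bijective in degrees at most $2$. It is enough to show that $\alpha$ is injective. For then $\alpha$ is an isomorphism and $X\cong X_Q$, and the condition on the rank follows from Example~\ref{ex-cone}.

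Suppose $\ker\alpha\ne0$. This homogeneous prime ideal meets $\bC[x]/(Q)$ only in $0$, so it has height $1$. It is therefore generated by one homogeneous element $g$, of degree $k\ge3$. Put $S=A/(g)\subset R$ and $Z'=\Proj S$. Then $Z'$ is an integral complete intersection of type $(2,k)$ in $\bP(1^{n+1},2)$. It has dimension $n-1$, and $S_2$ embeds it as a variety of degree $2^{n-1}k$. The inclusion $S\subset R$ gives a dominant morphism $\psi\colon U\map Z'$, and $\phi$ is the composite of $\psi$ with the generically finite projection $Z'\dashrightarrow Z$. So a general fibre of $\psi$ is a nonempty union of components of a general fibre of $\phi|_U$.

Take $n-1$ general elements of $S_2$. They vanish at $2^{n-1}k$ distinct general points of $Z'$. So their zero locus in $U$ is a union of at least $2^{n-1}k$ curves, whose closures have degree greater than $\frac13$ by $(*)$. Lemma~\ref{lem-bezout} with $j=2$ gives
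$$\tfrac13\cdot 2^{n-1}k<2^{n-1}.$$
This contradicts $k\ge3$.
\end{proof}

We record what this says about the boundary of the moduli space of hypersurfaces.

\begin{cor}
Let $X$ be a degeneration of $\bP^n$, $n\ge6$, with $\mld(X)>\frac{n-2}{2}$. Let the divisor $D\subset X$ be a limit of hypersurfaces of degree $d$. Then either $X=\bP^n$, or $X=X_Q$ and $D$ is a complete intersection of type $(2,d)$ in $\bP(1^{n+1},2)$. If $D$ is Cartier and $d$ is odd, then $X=\bP^n$.
\end{cor}

\begin{proof}
$D$ is the divisor of an element of $R_d$. If $\dim Z=n$ then $R$ is a polynomial ring. If $\dim Z<n$ then the proof of Proposition~\ref{prop-half} gives a curve of degree at most $\frac12$, so $X$ is singular, and $R=A$ as above. The rulings of $X_Q$ have degree $\frac12$, so $dH$ is not Cartier on $X_Q$ for $d$ odd.
\end{proof}

\section{Degenerations of quadrics}\label{quadric}

On a quadric the lines through a point already sweep out a divisor, so Section~\ref{direction} is not needed.

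\begin{proof}[Proof of Theorem~\ref{thm-quadric}]
Here $r=n$. By Lemma~\ref{lem-U}, every short curve meeting $U$ has degree greater than $\frac12$. So at most one component of a limit line meets $U$.

Let $u\in U$ and, after base change, let $\sigma$ be a section through $u$. Let $s\in\cR_1$ define the tangent hyperplane to the generic fibre at $\sigma$. We may assume that $s$ is not divisible by $t$. Then $s$ cuts out a divisor $D\in|H|$ containing $u$. Let $u'\in D\cap U$, $u'\ne u$. The divisor $(s=0)\subset\cX$ does not contain $X$, so after a further base change it contains a section $\sigma'$ through $u'$. The line joining $\sigma$ and $\sigma'$ lies on the generic fibre. So there is a limit line through $u$ and $u'$, and both points lie on its unique component meeting $U$. Thus $D\cap U\subset J_u$.

Since $\mld(X)>2$ and $\dim R_1=n+2$, Corollary~\ref{cor-divisor} gives $\dim Z=n$. Hence $X$ is a quadric by Lemma~\ref{lem-finite}. The constant is optimal by Example~\ref{ex-quadric}.
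\end{proof}

\section{Examples}\label{examples}

\begin{ex}\label{ex-cone}
Let $Q$ have rank $\rho\ge3$, and $n\ge3$. We claim that
$$\mld(X_Q)=\min\Bigl\{\frac{n-1}{2},\ \rho-2\Bigr\}.$$
Let $\tilde Z$ be the blowup of $Z=(Q=0)\subset\bP^n$ in its singular locus. Then $X_Q$ is resolved by the pullback to $\tilde Z$ of the $\bP^1$-bundle $\bP(\cO_Z\oplus\cO_Z(2))$. One exceptional divisor is the section lying over the vertex. A general fibre has degree $\frac12$, so the log discrepancy $a_0$ of this section satisfies $-2=-\frac{n+1}{2}+(a_0-1)$. Thus $a_0=\frac{n-1}{2}$. If $\rho\le n$ there is one more exceptional divisor. It comes from blowing up a transversal ordinary double point in $\bC^{\rho}$, so it has log discrepancy $\rho-2$. Both numbers are at least $1$, so further blowups do not lower the minimum. If $\rho=n+1$ then $\rho-2\ge a_0$. This proves the claim.

Since $\rho$ is an integer, $\mld(X_Q)>\frac{n-2}{2}$ iff $\rho>\frac n2+1$, and in that case $\mld(X_Q)=\frac{n-1}{2}$.
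\end{ex}

\begin{ex}\label{ex-two}
Let $Z=(Q_1=Q_2=0)\subset\bP^n$ be a smooth complete intersection of two quadrics, $n\ge5$. The family
$$(Q_1=ty_1,\ Q_2=ty_2)\subset\bP(1^{n+1},2,2)$$
gives a degeneration $X$ of $\bP^n$. It is singular along a line, with transversal singularity the cone over $(Z,\cO_Z(2))$. Since $-K_Z=\cO_Z(n-3)$, we have $\mld(X)=\frac{n-3}{2}$. The image of $\phi$ has codimension $2$, so $X$ is not of the form $X_Q$. Hence no threshold below $\frac{n-3}{2}$ can force a singular degeneration to be some $X_Q$.
\end{ex}

\begin{ex}\label{ex-quadric}
Let $Z=(Q_1=Q_2=0)\subset\bP^{n+1}$ be a smooth complete intersection of two quadrics, with $Q_1$ nondegenerate and $n\ge4$. The family
$$(Q_1=0,\ Q_2=ty)\subset\bP(1^{n+2},2)$$
degenerates the smooth $n$-dimensional quadric to the projective cone $X$ over $(Z,\cO_Z(2))$. Since $-K_Z=\cO_Z(n-2)$, we have $\mld(X)=\frac{n-2}{2}$. The vertex is not a hypersurface singularity, so $X$ is not a quadric.
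\end{ex}

\end{document}
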